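\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\LI}{\mathcal{L}}
\newcommand{\Rob}{\mathcal{R}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\eb}{\bar{e}}
\DeclareMathOperator{\ord}{ord}
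\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\cyc}{cyc}

\title[Exceptional zeros of abelian surfaces]{Anticyclotomic exceptional zeros and $\LI$-invariants of abelian surfaces at non-ordinary primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F67; Secondary 11F46, 11G10, 11G40}

\begin{document}

\begin{abstract}
Let $A$ be a modular abelian surface over $\Q$ with geometric endomorphism ring $\Z$, and let $p$ be an odd prime that divides the conductor exactly once and at which $A$ is not ordinary. The Fourier coefficients of the paramodular form of $A$ give rise to unbounded anticyclotomic $p$-adic $L$-functions with exceptional zeros. We prove the expected formula for their derivatives. We also show that the $\LI$-invariant in this formula never vanishes. As an application we obtain infinitely many non-vanishing anticyclotomic twists of the $L$-function of $A$ from a single non-vanishing Bessel period.
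\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The $p$-adic $L$-function of a rational elliptic curve with split multiplicative reduction at $p$ vanishes at the centre for a purely local reason. Mazur, Tate and Teitelbaum predicted in \cite{MTT} that its derivative is the algebraic part of the complex central value times the $\LI$-invariant $\log_p(q)/\ord_p(q)$, where $q$ is the Tate period. This is a theorem of Greenberg and Stevens (cf.~\cite{GS}). The anticyclotomic counterpart is due to Bertolini and Darmon (cf.~\cite{BD}) and has been extended to Hilbert modular forms (see \cite{BG}, \cite{Mol} and \cite{Xie}). To conclude that the zero is simple in analytic rank zero, one also needs the $\LI$-invariant to be non-zero. For rational elliptic curves this follows from the transcendence of $q$, proved in \cite{BDGP}.

Greenberg \cite{Gr} and, in the non-ordinary case, Benois \cite{Ben} have defined $\LI$-invariants for much more general motives. The exceptional zero conjecture then has two parts: the formula for the derivative and the non-vanishing of the $\LI$-invariant. Our aim is to prove both, in the anticyclotomic setting, for abelian surfaces without extra endomorphisms at non-ordinary primes of toric rank one. Such a surface is not parametrized by a Shimura curve and its Hodge--Tate weights are irregular, so neither modular symbols nor the Cerednik--Drinfeld theorem are available. To our knowledge both parts were open. We now describe the results more precisely.

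Let $A/\Q$ be an abelian surface of conductor $N$ with $\End(A_{\overline{\Q}})=\Z$. We assume that $A$ corresponds to a paramodular form $F$ of weight $2$. This is predicted in \cite{BK} and known in many cases (see \cite{BPP} and \cite{BCGP2}). Let $p$ be an odd prime dividing $N$ exactly once. Then $A$ has semistable reduction of toric rank one at $p$, and its Euler polynomial at $p$ is
$$(1-\xi X)(1-\alpha X)(1-\beta X),\qquad \xi=\pm1,\quad \alpha\beta=p.$$
We assume that the abelian part of the reduction is supersingular. Thus $\alpha$ and $\beta$ have valuation $1/2$ and are conjugate over $\Q_p$.

Let $K$ be an imaginary quadratic field in which all primes dividing $N$ split, $\p$ a prime of $K$ above $p$ and $m$ a positive integer prime to $N$. Write $\G_n$ for the ring class group of conductor $mp^n$ and $\G_\infty=\varprojlim\G_n$. The Fourier coefficients of $F$ at the binary quadratic forms attached to the classes in $\G_n$ define a Stickelberger element $\theta_n\in\Q[\G_n]$. Its character values are Bessel periods. Furusawa and Morimoto \cite{FM} have shown that, for tempered representations, the square of the absolute value of such a period is the central value $L(A/K,\chi,1)$ up to explicit global factors and local integrals. As in \cite{BD}, the conjecture is therefore phrased in terms of the square roots $\chi(\theta_n)$.

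In Section \ref{sec:stick} we construct a distribution $\Theta_\alpha$ of order $1/2$ on $\G_\infty$ that interpolates these periods. Under an ordinarity hypothesis, anticyclotomic $p$-adic $L$-functions of paramodular forms were constructed by Hsieh and Yamana in \cite{HY}. For a character $\chi$ of $\G_0$ we find
$$\int\chi\,d\Theta_\alpha=\Bigl(1-\frac{\xi}{\chi(\p)}\Bigr)\Bigl(1-\frac{\chi(\p)}{\alpha}\Bigr)\Bigl(1-\frac{1}{\chi(\p)\alpha}\Bigr)\chi(\theta_0).$$
Hence there is an exceptional zero if $\chi(\p)=\xi$. In that case we prove in Theorem \ref{leading} that
\begin{equation}\label{intro1}
\int\chi\lambda\,d\Theta_\alpha=\bigl(\LI_\alpha(A)-\LI(K)\bigr)\Bigl(1-\frac{\xi}{\alpha}\Bigr)^2\chi(\theta_0).
\end{equation}
Here $\lambda\colon\G_\infty\to\Q_p$ is the anticyclotomic logarithm, normalized to be $\log_p$ on the units at $\p$. The number $\LI(K)\in\Q_p$ depends only on $K$, and $\LI_\alpha(A)\in\Q_p(\alpha)$ is the Fontaine--Mazur invariant of the subquotient of $D_{\rm st}(V_pA)$ selected by $\alpha$. In Theorem \ref{nonvanishing} we show that
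\begin{equation}\label{intro2}
\LI_\alpha(A)\notin\Q_p.
\end{equation}
So the first factor in \eqref{intro1} is never zero, and the exceptional zero is simple if and only if $\chi(\theta_0)\neq0$.

No transcendence theory enters the proof of \eqref{intro2}. The difference between $\LI_\alpha(A)$ and its conjugate measures the failure of the Raynaud extension of $A$ to split, and a splitting would produce an elliptic curve inside $A$. This is a local analogue of Perrin-Riou's observation in \cite{PR} that the two $p$-adic heights at a supersingular prime differ by a multiple of the square of a logarithm.

For \eqref{intro1} we view the Fourier coefficients of a $p$-stabilization of $F$ as harmonic cochains on the tree of $\GL_2(\Q_p)$. We lift the stabilization to first order in a vector-valued weight direction, using the families of Andreatta, Iovita and Pilloni \cite{AIP}. The eigenvariety is not known to be smooth in weight $2$ and the lift need not be an eigenform. However, a variant of the argument of \cite{GS} and \cite{Co} shows that it is an eigenvector for one quotient of Hecke operators at $p$, and this suffices. The idea of computing automorphic $\LI$-invariants from a deformation of the weight comes from \cite{BDI} and \cite{GR}. The passage from there to the derivative uses the cocycles of \cite{Sp} and \cite{DS}, in the anticyclotomic form given in \cite{BG}.

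We do not treat primes of toric rank two or the cyclotomic direction, and we do not evaluate the local integrals of \cite{FM}.

\bigskip
\textbf{Notations}.
The hypotheses on $A$, $p$ and $K$ made above are in force throughout. We write $N=pN'$ and $a_p=\alpha+\beta$. Modularity means that there is a non-zero cusp form $F$ of weight $2$ for the paramodular group $\mathrm{K}(N)$, with integral Fourier coefficients, which generates an irreducible automorphic representation $\pi$ of $\mathrm{PGSp}_4$ whose spin $L$-function has the same Euler factors as $L(A,s)$.

We fix embeddings of $\overline{\Q}$ into $\mathbb{C}$ and $\overline{\Q}_p$, and a sufficiently large finite extension $E$ of $\Q_p(\alpha)$. We normalize $|p|=p^{-1}$ and $\log_p(p)=0$. The functor $D_{\rm st}$ is covariant and $\Q_p(1)$ has Hodge--Tate weight $1$. Local class field theory sends $p$ to a geometric Frobenius, so the cyclotomic character is $\cyc(x)=x|x|$.

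A distribution is a finitely additive function on compact open sets. A distribution on a compact open subset of $\Q_p$ has order $1/2$ if its values on balls of radius $p^{-n}$ are $O(p^{n/2})$. The Riemann sums of a Lipschitz function then converge, because successive sums differ by $O(p^{-n/2})$. This defines the integral.

\section{Fourier coefficients and harmonic cochains}

In this section we decompose $F$ under the Hecke operators at $p$. Each of the three components defines a family of cochains on the Bruhat--Tits tree.

\subsection{Hecke operators at $p$}
Let $\Gamma$ be the group of matrices in $\mathrm{K}(N)\cap\mathrm{Sp}_4(\Z)$ whose lower left $2\times2$ block is divisible by $p$. It has Iwahori level at $p$ and Klingen level $N'$.

An \emph{index} is a tuple $(L,C,Q,u)$ consisting of
\begin{itemize}
\item a free $\Z[1/p]$-module $L$ of rank two and a cyclic subgroup $C\subseteq L/N'L$ of order $N'$,
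\item a basis $u=(u_1,u_2)$ of $L\otimes\Q_p$ and
\item a positive definite quadratic form $Q$ on $L$ that is integral on the lattice $\Lambda=L\cap(\Z_pu_1+\Z_pu_2)$.
\end{itemize}
Choose a basis of $\Lambda$ whose second vector generates $C$ and is proportional to $u_2$ modulo $p\Lambda$. For $h\in S_2(\Gamma)$ let $h[Q;u]$ be the Fourier coefficient of $h$ at the matrix of $Q$ in this basis. It depends only on the isomorphism class of the index. The pair $(L,C)$ is suppressed from the notation. We write $\det(u)\in\Z_p^\ast/\{\pm1\}$ for the determinant of $u$ with respect to a basis of $\Lambda$.

The Siegel and the Klingen operator at $p$ commute and act by
\begin{equation}\label{hecke}
(U_1h)[Q;u]=h[pQ;u],\qquad (U_2h)[Q;u]=\sum_{j=0}^{p-1}h[Q;u_1+ju_2,pu_2].
\end{equation}
We recall their eigenvalues in an arbitrary weight $(k_1,k_2)$. Consider an unramified principal series with spin parameters $\gamma_1,\dots,\gamma_4$, where $\gamma_1\gamma_4=\gamma_2\gamma_3=p^{k_1+k_2-3}$. The eigenvalues of $(U_1,U_2)$ on its Iwahori invariants are the eight pairs
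\begin{equation}\label{pairs}
(\gamma_i,\ p^{2-k_2}\gamma_i\gamma_j),\qquad j\neq i,\ 5-i.
\end{equation}

\begin{Lemma}\label{local}
\begin{enumerate}[(i)]
\item We have $F=F_\alpha+F_\beta+F_\xi$ with $U_1F_\gamma=\gamma F_\gamma$. Moreover, $U_2F_\gamma=\xi\gamma F_\gamma$ for $\gamma\in\{\alpha,\beta\}$ and $(U_2-\xi\alpha)(U_2-\xi\beta)F_\xi=0$.
\item If $Q(u_2)$ is a unit, then $F[Q;u]=0$.
\item For every index, $F[pQ;u_1,u_2]=-\xi F[Q;u_2,pu_1]$.
\item If $Q(u_1)=Q(u_2)=0$ and the discriminant of $Q$ on $\Lambda$ is prime to $p$, then
$$F[pQ;u]+F[p^{-1}Q;u_1,pu_2]+F[p^{-1}Q;pu_1,u_2]=(\xi+a_p)F[Q;u].$$
\end{enumerate}
\end{Lemma}

\begin{proof}
The representation $\pi_p$ has Iwahori invariants, and its Euler polynomial has three reciprocal roots, of complex absolute values $1,\sqrt p,\sqrt p$. By the tables in Appendix A of \cite{RS} it is tempered of type IIa, its Iwahori invariants have dimension four, and its Atkin--Lehner eigenvalue is $\varepsilon=-\xi$. It is a constituent of the principal series with parameters $\xi,\alpha,\beta,p\xi$. Casselman's criterion for temperedness excludes the four pairs in \eqref{pairs} that involve $p\xi$. The remaining ones are $(\alpha,\xi\alpha)$, $(\beta,\xi\beta)$, $(\xi,\xi\alpha)$ and $(\xi,\xi\beta)$. They are distinct, and (i) follows.

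Claim (ii) holds because $F$ is invariant under translation of the lower right entry of its argument by $1/p$. The Atkin--Lehner involution at $p$ is represented by an element of the Siegel Levi subgroup, which replaces $(pQ;u_1,u_2)$ by $(Q;u_2,pu_1)$. This gives (iii).

By Theorem 7.5.3 of \cite{RS} the eigenvalue $\tau$ of the paramodular Hecke operator $T_{0,1}$ at $p$ satisfies $\tau+\varepsilon=p(\xi+a_p)$. The action of this operator on Fourier coefficients is computed in Lemma 1 of \cite{Mar}. For an index as in (iv) we discard the terms that are not integral or vanish by (ii). What remains is
$$\tau F[Q;u]=pF[pQ;u]+pF[p^{-1}Q;u_1,pu_2]+pF[p^{-1}Q;pu_1,u_2]-\varepsilon F[Q;u],$$
which is the claim.
\end{proof}

The $\alpha$-stabilization of $F$ is
$$f=\alpha^{-2}(U_1-\xi)(U_1-\beta)F=(1-\xi/\alpha)(1-\beta/\alpha)F_\alpha.$$

\subsection{Cochains on the Bruhat--Tits tree}\label{sec:cochains}
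Let $\OO_n\subseteq K$ be the order of conductor $mp^n$ and $\OO=\OO_0$. Fix an ideal $\mathfrak{n}$ with $\OO/\mathfrak{n}\cong\Z/N'\Z$. We have $\G_n=\widehat{K}^\ast/K^\ast\widehat{\OO}_n^\ast$, and $\G_\infty$ is the quotient of $\widehat{K}^\ast$ by $K^\ast\Z_p^\ast\prod_{\ell\neq p}(\OO\otimes\Z_\ell)^\ast$.

Write $K_p=K\otimes\Q_p=\Q_pe\oplus\Q_p\eb$, where $e$ is the idempotent belonging to $\p$. We identify $\Q_p^\ast$ with $K_\p^\ast$. It acts on $K_p$ by $x\cdot(ae+b\eb)=xae+b\eb$, and we get a homomorphism $\rec\colon\Q_p^\ast\to\G_\infty$ with open image. Put $\sigma=\rec(p)$. Its image in $\G_0$ is the class of $\p$.

A basis $u=(u_1,u_2)$ of $K_p$ determines the vertex $[u]$ of the tree given by the lattice $\Z_pu_1+\Z_pu_2$. Put $u^\ast=(u_2,pu_1)$. We attach to $u$ the oriented edge from $[u]$ to $[u^\ast]$, so that $u^\ast$ gives the opposite edge. Let $o(u)$ be the valuation of the determinant of $u$ with respect to $(e,\eb)$.

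Let $t\in\widehat{K}^\ast$. Its components away from $p$ define an invertible $\OO[1/p]$-ideal $L$, and we put $C=\mathfrak{n}L/N'L$. Let $Q$ be a positive multiple of the norm form that is primitive on $L$ and such that $(L,C,Q,t_pu)$ is an index. Its discriminant on $\Lambda$ has valuation $2d$ for some integer $d\geq0$. For $\gamma\in\{\alpha,\beta,\xi\}$ we define
$$c_\gamma(t;u)=\xi^{o(u)}\gamma^{-d}F_\gamma[Q;t_pu].$$
The form $Q$ is unique up to a power of $p$, and the choice does not matter since $U_1F_\gamma=\gamma F_\gamma$. Isomorphic indices have equal coefficients. Hence $c_\gamma(t;u)$ depends only on the class of $t$ in $\G_\infty$ and on the edge attached to $u$. By construction,
\begin{equation}\label{equiv}
c_\gamma(t\rec(x);u)=\xi^{\ord_p(x)}c_\gamma(t;x\cdot u).
\end{equation}
For a function $g$ on bases put $(Ug)(u)=\sum_{j=0}^{p-1}g(u_1+ju_2,pu_2)$. Let $T$ be the adjacency operator on functions on vertices.

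\begin{Lemma}\label{cochains}
\begin{enumerate}[(i)]
\item We have $c_\gamma(t;u^\ast)=-c_\gamma(t;u)$ for all $\gamma$.
\item We have $Uc_\alpha=c_\alpha$ and $Uc_\beta=c_\beta$, i.e.~these two cochains are harmonic.
\item There is a function $S(t;v)$ on vertices, with the equivariance \eqref{equiv}, such that $TS=\xi a_pS$ and $c_\xi(t;u)=S(t;[u])-S(t;[u^\ast])$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Apply Lemma \ref{local} (iii) to $p^kQ$ for all $k\geq0$. As $\alpha,\beta,\xi$ are distinct, we obtain $\gamma F_\gamma[Q;u]=-\xi F_\gamma[Q;u^\ast]$ for each $\gamma$. Passing from $u$ to $u^\ast$ raises both $o$ and $d$ by one, which proves (i). In the same way Lemma \ref{local} (i) gives (ii), and also $P(U)c_\xi=0$ for
$$P(X)=(X-\xi\alpha)(X-\xi\beta)=P(1)+(X+1-\xi a_p)(X-1).$$

Note that $P(1)\neq0$. We drop $t$ from the notation and let $P(1)S(v)$ be the sum of $c_\xi$ over the edges leaving $v$. The edges occurring in $(Uc_\xi)(u)$ are the opposites of the other $p$ edges leaving $[u]$. Thus $((U-1)c_\xi)(u)=-P(1)S([u])$, and $P(U)c_\xi=0$ becomes
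$$c_\xi(u)=\bigl(TS+(1-\xi a_p)S\bigr)([u])-S([u^\ast]).$$
Summing over the edges leaving a vertex gives $P(1)S=pTS+(p+1)(1-\xi a_p)S$. This simplifies to $TS=\xi a_pS$, and (iii) follows.
\end{proof}

\section{Paramodular Stickelberger elements}\label{sec:stick}

We attach a distribution on $\G_\infty$ to the harmonic cochains of $f$ and express its values at characters through the Fourier coefficients of $F$.

\subsection{Distributions}
Put $w_n=|\OO_n^\ast|/2$, so that $w_n=1$ for $n\geq1$. The basis $u^{(n)}=(e+\eb,p^ne)$ spans $\OO_n\otimes\Z_p$.

\begin{Def}
The Stickelberger element of conductor $mp^n$ is
$$\theta_n=w_n^{-1}\sum_{t\in\G_n}F[Q;t_pu^{(n)}]\cdot t\in\Q[\G_n],$$
where $Q$ is the primitive quadratic form on the ideal $t\OO_n$.
\end{Def}

Let $c=(1-\xi/\alpha)(1-\beta/\alpha)c_\alpha$ be the cochain belonging to $f$. By Lemma \ref{cochains} (ii) the rule
$$\mu_t(x+y\Z_p)=c(t;xe+\eb,ye),\qquad x\in\Q_p,\ y\in\Q_p^\ast,$$
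defines a distribution on $\Q_p$. If $|y|\leq|x|$, we can compute this value with $d=\ord_p(y/x)$. The coefficients of $f$ are $p$-adically bounded and $|\alpha|=p^{-1/2}$, so $\mu_t$ has order $1/2$ on compact open subsets of $\Q_p^\ast$. From \eqref{equiv} we get
\begin{equation}\label{muequiv}
\mu_{t\rec(x)}(W)=\xi^{\ord_p(x)}\mu_t(xW)
\end{equation}
for every compact open set $W\subseteq\Q_p$.

Let $\Theta_\alpha$ be the distribution on $\G_\infty$ which, for $n\geq1$, gives the fibre over $t\in\G_n$ the mass $\mu_t(1+p^n\Z_p)$. The map $(\Z/p^n\Z)^\ast\to\ker(\G_n\to\G_0)$ is surjective with kernel of order $w_0$. Therefore
\begin{equation}\label{unfold}
\int g\,d\Theta_\alpha=w_0^{-1}\sum_{t\in\G_0}\int_{\Z_p^\ast}g(t\rec(x))\,d\mu_t(x)
\end{equation}
for every locally analytic function $g$ and every choice of lifts $t\in\G_\infty$. Finally we put
$$\Theta_\alpha^\flat=w_0^{-1}\sum_{t\in\G_0}\mu_t(\Z_p)\cdot t\in E[\G_0].$$

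\subsection{Interpolation formulae}

\begin{Proposition}\label{interpolation}
\begin{enumerate}[(i)]
\item Let $n\geq1$ and let $\chi$ be a character of $\G_n$ that does not factor through $\G_{n-1}$. Then $\int\chi\,d\Theta_\alpha=(\xi\alpha)^{-n}\chi(\theta_n)$.
\item Let $\chi$ be a character of $\G_0$. Then $\int\chi\,d\Theta_\alpha=(1-\xi\chi(\sigma)^{-1})\chi(\Theta_\alpha^\flat)$ and
$$\chi(\Theta_\alpha^\flat)=(1-\chi(\sigma)\alpha^{-1})(1-\chi(\sigma)^{-1}\alpha^{-1})\chi(\theta_0).$$
\end{enumerate}
\end{Proposition}

\begin{proof}
Put $v_k=[u^{(k)}]$. For $k\geq1$ the edge $u^{(k)}$ leads from $v_k$ to $v_{k-1}$, and $u^{(0)}$ leads from $v_0$ to $p^{-1}\cdot v_0$. Whenever $\chi$ factors through $\G_k$ we set
$$X_\gamma(k)=w_k^{-1}\sum_{t\in\G_k}\chi(t)c_\gamma(t;u^{(k)}),\qquad H(k)=w_k^{-1}\sum_{t\in\G_k}\chi(t)S(t;v_k).$$
Then
\begin{equation}\label{support}
\sum_\gamma(\xi\gamma)^kX_\gamma(k)=\chi(\theta_k),\qquad \sum_\gamma(\xi\gamma)^{k-1}X_\gamma(k)=0\quad\text{if }k\geq1.
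\end{equation}
The first equality holds by definition. For the second, apply Lemma \ref{local} (ii) to the basis $t_p(p^{k-1}e,e+\eb)$ with its primitive form, and note that $(p^{k-1}e,e+\eb)^\ast=u^{(k)}$.

(i) Lemma \ref{cochains} (ii) gives $X_\gamma(n+1)=X_\gamma(n)$ for $\gamma\in\{\alpha,\beta\}$. The sum of $\chi(t)S(t;v_{n-1})$ over $\G_n$ is zero. So Lemma \ref{cochains} (iii) gives
$$X_\xi(n)=H(n),\qquad X_\xi(n+1)=H(n+1)-pH(n)=(\xi a_p-p)H(n).$$
Put $x_\gamma=(\xi\gamma)^{n-1}X_\gamma(n)$. The second part of \eqref{support} for $k=n$ and $k=n+1$ reads
$$x_\alpha+x_\beta+x_\xi=0,\qquad \xi\alpha x_\alpha+\xi\beta x_\beta+(\xi a_p-p)x_\xi=0.$$
Eliminating $x_\xi$ we find $\beta(\alpha-\xi)x_\alpha+\alpha(\beta-\xi)x_\beta=0$. Hence
$$\chi(\theta_n)=\xi(\alpha-\xi)x_\alpha+\xi(\beta-\xi)x_\beta=(\xi\alpha)^n(1-\xi/\alpha)(1-\beta/\alpha)X_\alpha(n),$$
which is the claim.

(ii) Put $z=\xi\chi(\sigma)$ and $y=z+z^{-1}$. By \eqref{muequiv} we have $\mu_t(\Z_p^\ast)=\mu_t(\Z_p)-\xi\mu_{t\sigma}(\Z_p)$. Together with \eqref{unfold} this proves the first formula. Equivalently, $X_\alpha(1)=(1-z^{-1})X_\alpha(0)$, and the same holds for $\beta$.

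The neighbours of $v_0$ are $p^{\pm1}\cdot v_0$ and the $p-1$ translates of $v_1$ by $\Z_p^\ast$. Hence $H(1)=(\xi a_p-y)H(0)$, and
$$X_\xi(0)=(1-z)H(0),\qquad X_\xi(1)=(\xi a_p-y-p+1)H(0).$$
Now the relation $\sum_\gamma X_\gamma(1)=0$ says that $(1-z^{-1})\chi(\theta_0)=(1-\xi\alpha)(1-\xi\beta)H(0)$. Thus
$$X_\xi(0)=\frac{2-y}{(1-\xi\alpha)(1-\xi\beta)}\,\chi(\theta_0).$$
Lemma \ref{local} (iv) for the bases $t_p(\eb,e)$ gives $\sum_\gamma\gamma X_\gamma(0)=(\xi+a_p-\xi y)\chi(\theta_0)$. Subtracting $\beta\sum_\gamma X_\gamma(0)=\beta\chi(\theta_0)$ we obtain
$$(\alpha-\beta)X_\alpha(0)=(\xi+\alpha-\xi y)\chi(\theta_0)-(\xi-\beta)X_\xi(0)=\frac{\alpha^2-\xi\alpha y+1}{\alpha-\xi}\,\chi(\theta_0).$$
Since $\chi(\Theta_\alpha^\flat)=(1-\xi/\alpha)(1-\beta/\alpha)X_\alpha(0)$, the second formula follows.
\end{proof}

\begin{Remark}
If $z\neq1$, the case $k=2$ of \eqref{support} can replace Lemma \ref{local} (iv) and leads to the same formula. The Hecke relation is needed only at the exceptional characters.
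\end{Remark}

\section{$\LI$-invariants}

We define the $\LI$-invariant of $A$ and prove that it does not lie in $\Q_p$. Afterwards we show that it governs the variation of $U_2U_1^{-1}$ with the weight.

\subsection{The Raynaud extension}\label{sec:raynaud}
Over $\Q_p$ the surface $A$ is the rigid analytic quotient of a semi-abelian variety $\widetilde{A}$ by a lattice of rank one. Here $\widetilde{A}$ is an extension of an elliptic curve $B$ with good supersingular reduction by an unramified torus of dimension one. Put $V=V_pA$ and $D=D_{\rm st}(V)\otimes\Q_p(\alpha)$. Then $D$ has a basis $e_0,e_1,e_\alpha,e_\beta$ of Frobenius eigenvectors with eigenvalues
$$\xi,\qquad \xi/p,\qquad \alpha/p,\qquad \beta/p.$$
The last three vectors span the part coming from the crystalline representation $V_p\widetilde{A}$. As $A$ has bad reduction, $V$ is not crystalline (cf.~\cite{CI}). So we may assume that the monodromy operator sends $e_0$ to $e_1$.

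The plane $\langle e_\alpha,e_1\rangle$ is stable under Frobenius and monodromy. Its Newton number is $-3/2$, and its Hodge number is $-2$ plus the dimension of its intersection with $\Fil^0D$. The same is true for $\beta$, so weak admissibility forces
\begin{equation}\label{noncrit}
\Fil^0D\cap\langle e_\alpha,e_1\rangle=\Fil^0D\cap\langle e_\beta,e_1\rangle=0.
\end{equation}
Therefore the subquotient $\langle e_\alpha,e_1,e_0\rangle/\langle e_\alpha\rangle$ has $\Fil^0$ spanned by $e_0+l_\alpha e_1$ for a unique scalar $l_\alpha$, which depends only on its isomorphism class. It is the filtered module of a non-crystalline representation $W_\alpha$. After twisting by the unramified character with value $\xi$, this is an extension of the trivial character by the cyclotomic character. By Kummer theory it defines an element
$$q_\alpha\in \mathrm{H}^1(\Q_p,\Q_p(\alpha)(1))=\Q_p^\ast\,\widehat{\otimes}\,\Q_p(\alpha),$$
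unique up to a scalar, with $\ord_p(q_\alpha)\neq0$.

\begin{Def}
The $\LI$-invariant of $A$ with respect to $\alpha$ is
$$\LI_\alpha(A)=\log_p(q_\alpha)/\ord_p(q_\alpha).$$
\end{Def}

In the terminology of \cite{Ben}, the representation $W_\alpha$ is the exceptional subquotient attached to the regular submodule $\langle e_\alpha,e_1\rangle$.

\begin{Theorem}[Non-vanishing]\label{nonvanishing}
We have $\LI_\alpha(A)\notin\Q_p$.
\end{Theorem}

\begin{proof}
The non-trivial automorphism of $\Q_p(\alpha)$ sends $\LI_\alpha(A)$ to $\LI_\beta(A)$. Suppose that these are equal. Then $W_\alpha\cong W_\beta$, and hence $l_\alpha=l_\beta$.

By \eqref{noncrit} we may rescale $e_\alpha$ so that $\Fil^0D$ has a basis
$$\omega_1=e_\alpha+e_\beta+xe_1,\qquad \omega_2=e_0+ye_\alpha+l_\alpha e_1.$$
Looking at $\omega_2-y\omega_1$ we see that $l_\beta=l_\alpha-xy$. So $xy=0$. A polarization of $A$ gives a symplectic form on $D$, on which Frobenius acts with multiplier $p^{-1}$ and for which $\Fil^0D$ is isotropic. Comparing eigenvalues shows that $\langle e_0,e_1\rangle$ is orthogonal to $\langle e_\alpha,e_\beta\rangle$. Thus $(e_1,e_0)$ and $(e_\beta,e_\alpha)$ are non-zero, and
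$$0=(\omega_1,\omega_2)=x\,(e_1,e_0)+y\,(e_\beta,e_\alpha).$$
It follows that $x=y=0$.

Now $\langle e_\alpha,e_\beta\rangle$ is a weakly admissible submodule, and it is defined over $\Q_p$. It yields a Galois equivariant section of $V_p\widetilde{A}\to V_pB$. Over the unramified quadratic extension $M$ of $\Q_p$ the torus splits, and $\widetilde{A}$ is classified by a point $P\in B^\vee(M)$. The class of the extension $V_p\widetilde{A}$ in $\mathrm{H}^1(M,V_pB^\vee)$ is, up to sign, the Kummer class of $P$. Hence $P$ is torsion and there is a non-zero homomorphism $B_M\to\widetilde{A}_M$.

The uniformization $\widetilde{A}\to A$ has discrete kernel, so the composite is a non-zero rigid analytic homomorphism $B_M\to A_M$. It is algebraic by rigid GAGA. Thus $A$ is not geometrically simple, which contradicts $\End(A_{\overline{\Q}})=\Z$.
\end{proof}

\subsection{Families of Siegel modular forms}
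Let $\mathcal{U}$ be a small closed polydisc with coordinates $s_1,s_2$ and affinoid algebra $\mathcal{A}$ over $E$. We view it as a neighbourhood of the weight $(2,2)$ by means of the characters $\kappa_i(x)=x^2\exp(s_i\log_px)$ of $\Z_p^\ast$. We call an integral weight $(k_1,k_2)$ in $\mathcal{U}$ \emph{very regular} if $k_2\geq10$ and $k_1-k_2\geq10$. These weights are Zariski dense in $\mathcal{U}$, however small $\mathcal{U}$ is. We need the following result (see Theorem 7.1.1, Section 8.1 and Proposition 8.2.3.3 of \cite{AIP}).

\begin{Theorem}[Andreatta--Iovita--Pilloni]\label{aip}
If $\mathcal{U}$ is small enough, the families over $\mathcal{U}$ of locally analytic overconvergent cusp forms of level $\Gamma$ and of slope at most $1$ for $U_1U_2$ form a finite projective $\mathcal{A}$-module $\bS$. Its fibre at each weight is the corresponding space of forms of that weight. The operators $U_1$, $U_2$ and the Hecke operators $T_\ell$ at almost all primes act on $\bS$, commute and have integral eigenvalues. The fibre at $(2,2)$ contains the classical forms of slope at most $1$. The fibres at very regular weights consist of classical forms.
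\end{Theorem}

In \cite{AIP} the level away from $p$ is a principal congruence subgroup. Our version follows by taking invariants under a finite group. The form $f$ has slope $1$, so it lies in the fibre at $(2,2)$.

These families have Fourier expansions (see also Section 3 of \cite{Liu}). An index determines Mumford's degenerating abelian surface with toric part $\Lambda\otimes\mathbb{G}_m$ and subgroup $C\otimes\mu_{N'}$. The basis $u$ trivializes the multiplicative part of its $p$-divisible group, and so gives an Iwahori structure and a Hodge--Tate basis of the invariant differentials. We evaluate $h\in\bS$ on these data and let $h[Q;u]\in\mathcal{A}$ be the coefficient of $q^Q$. It is $\mathcal{A}$-linear in $h$, depends only on the isomorphism class of the index and has the following properties.
\begin{enumerate}[(F1)]
\item For $x_1,x_2\in\Z_p^\ast$ and $y\in\Z_p$ we have
$$h[Q;x_1u_1+yu_2,x_2u_2]=\kappa_2(x_1)\kappa_1(x_2)h[Q;u].$$
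\item The operators $U_1$ and $U_2$ act by \eqref{hecke}.
\item We have $h[Q;u]=O(1)$ and $h[Q;u_1,u_2+yu_1]-h[Q;u]=O(|y|)$ for $y\in p\Z_p$, with constants depending only on $h$.
\item If $h$ specializes in weight $(2,2)$ to a classical form $h_0$, then $h[Q;u]$ specializes to $\det(u)^2h_0[Q;u]$.
\end{enumerate}
Indeed, (F1) is the homogeneity in the definition of a family. For comparison, a classical form of weight $(k_1,k_2)$ has coefficients $P(u_2)\det(u)^{k_2}$ with $P$ homogeneous of degree $k_1-k_2$, which also explains (F4). The Hecke correspondences are given by the same isogenies as in the classical case, and are normalized to carry Hodge--Tate bases to Hodge--Tate bases. This gives (F2). Finally, a family is by definition a bounded analytic function on a neighbourhood of fixed radius of the Hodge--Tate bases, so (F3) is Cauchy's estimate.

We also need Galois representations (see \cite{We}, Theorem 3.5 of \cite{Mok} and Theorem 2.7.1 of \cite{BCGP1}; the last two build on Arthur's classification). A classical cuspidal eigenform of level $\Gamma$ and weight $k_1\geq k_2\geq3$ has a semisimple four-dimensional $p$-adic representation whose trace at an arithmetic Frobenius at $\ell$ is the eigenvalue of $T_\ell$. It is de Rham at $p$ with Hodge--Tate weights
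$$0,\qquad k_2-2,\qquad k_1-1,\qquad k=k_1+k_2-3.$$
If the local component at $p$ is an irreducible unramified principal series with parameters $\gamma_i$, then the representation is crystalline with Frobenius eigenvalues $\gamma_ip^{-k}$.

\subsection{Derivatives of Hecke operators}
In this subsection we assume that $f\neq0$. Let $\bT\subseteq\End_{\mathcal{A}}(\bS)$ be the $\mathcal{A}$-algebra generated by the $T_\ell$, $U_1$ and $U_2$. Let $X$ be its affinoid space, $x_0\in X(E)$ the point of $f$ and $Z\subseteq X$ the set of points of very regular weight. We will repeatedly shrink $\mathcal{U}$, replace $X$ by the connected component of $x_0$ and replace $\bS$ by the corresponding summand. Since $X$ is finite over $\mathcal{U}$, this gives a basis of neighbourhoods of $x_0$.

Consider an automorphic representation that contributes to a point of $Z$. By \eqref{pairs} its parameters at $p$ are the values of
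\begin{equation}\label{params}
\gamma_1=U_1,\quad \gamma_2=p^{k_2-2}U_2/U_1,\quad \gamma_3=p^{k_1-1}U_1/U_2,\quad \gamma_4=p^k/U_1.
\end{equation}
Any two of their valuations differ by more than one. So the principal series is irreducible and the eight pairs \eqref{pairs} are distinct. It follows that $\bT$ acts semisimply on the fibres of $\bS$ at very regular weights. An element of $\bT$ that vanishes on $Z$ therefore kills all these fibres and is zero. Thus $X$ is reduced and $Z$ is Zariski dense in $X$.

By Proposition 7.1.1 of \cite{Ch} the $T_\ell$ are the Frobenius traces of a continuous pseudo-character with values in $\bT$. At $x_0$ this is the trace of $V$, which is absolutely irreducible by Faltings' theorem. After shrinking, the pseudo-character is the trace of a continuous representation $\Gal(\overline{\Q}/\Q)\to\GL_4(\bT)$ (see Section 1.4 and Lemma 4.3.7 of \cite{BC}). Let $\bD$ be the $(\varphi,\Gamma)$-module of its restriction to $\Q_p$, over the relative Robba ring $\Rob_X$. Define characters $\psi_i\colon\Q_p^\ast\to\bT^\ast$ by
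$$\begin{array}{c|cccc}
 & \psi_1 & \psi_2 & \psi_3 & \psi_4\\ \hline
x\in\Z_p^\ast & \kappa_1(x)\kappa_2(x)x^{-3} & \kappa_1(x)x^{-1} & \kappa_2(x)x^{-2} & 1\\
p & U_1 & U_2/U_1 & U_1/U_2 & 1/U_1
\end{array}$$
The next lemma is in the spirit of Section 6 of \cite{KPX}. We include a proof because $x_0$ has irregular weight and we cannot afford to blow up $X$.

\begin{Lemma}\label{triangulation}
After shrinking, $\bD$ has a filtration $0=\bD_0\subset\dots\subset\bD_4=\bD$ with $\bD_i/\bD_{i-1}\cong\Rob_X(\psi_i)$. The fibre of $\bD_3/\bD_1$ at $x_0$ is the $(\varphi,\Gamma)$-module of $W_\alpha$.
\end{Lemma}

\begin{proof}
By \cite{Ber}, a flag in $D_{\rm st}$ that is stable under Frobenius and monodromy gives a triangulation. Its parameters are read off from the Frobenius eigenvalues and the induced Hodge filtrations on the graded pieces. At a point of $Z$ we take the flag given by the order in \eqref{params}. The Newton number of each step exceeds the smallest possible Hodge number by $\ord_p(U_1)$ or $\ord_p(U_2)$. This is less than every gap between the Hodge--Tate weights. So each step has the smallest possible Hodge number, and the parameters are the $\psi_i$. At $x_0$ we take the flag
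$$\langle e_\alpha\rangle\subset\langle e_\alpha,e_1\rangle\subset\langle e_\alpha,e_1,e_0\rangle.$$
By \eqref{noncrit} the weights occur in the order $1,1,0,0$, and the parameters are again the $\psi_i$.

Suppose that we have constructed $\bD_{i-1}$, that $\bD/\bD_{i-1}$ is a $(\varphi,\Gamma)$-module and that $\bD_{i-1}$ specializes to the given step at $x_0$ and on $Z$. Put $\bM=(\bD/\bD_{i-1})(\psi_i^{-1})$. The fibres of $\bM$ at these points have non-zero $\mathrm{H}^0$. At $x_0$ this space is one-dimensional. Indeed, $\mathrm{H}^0(\Rob_E(\psi))$ vanishes unless $\psi(x)=x^{-n}$ with $n\geq0$. For $j>i$ the character $\psi_j/\psi_i$ at $x_0$ is either unramified with value $\xi/\alpha$ at $p$, or equal to $x^{-1}$ on units with value $1$, $\xi/\alpha$ or $\alpha^{-2}$ at $p$. None of these is of the form $x^{-n}$, because $\alpha^2\neq\alpha\beta=p$.

By Section 4.4 of \cite{KPX} the cohomology of $\bM$ is computed, compatibly with base change, by a complex of finite projective $\bT$-modules in degrees $0,1,2$. So the dimension of $\mathrm{H}^0$ of the fibres is upper semicontinuous. It is at least one everywhere by the density of $Z$, and after shrinking it is equal to one. As $X$ is reduced, $\mathrm{H}^0(\bM)$ is then locally free of rank one and commutes with base change. Shrink again and choose a generator $g$. At $x_0$ and on $Z$ it generates the next step of the triangulation.

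It remains to show that $\bM/\Rob_Xg$ is a $(\varphi,\Gamma)$-module. View $g$ as a section of a vector bundle on the product of $X$ with a half-open annulus. Choose a closed subannulus $\mathcal{C}$ whose iterated preimages under $\varphi$ cover a neighbourhood of the open end. Since $g$ is saturated at $x_0$, we may assume that it has no zero on $\{x_0\}\times\mathcal{C}$. So some linear form on the bundle over $X\times\mathcal{C}$ sends $g$ to a function that is $1$ on $\{x_0\}\times\mathcal{C}$. After shrinking $X$ this function is invertible. Then $g$ has no zero on $X\times\mathcal{C}$, and since $\varphi(g)=g$ it has none on the preimages. The quotient by $g$ is therefore a vector bundle, and it is a $(\varphi,\Gamma)$-module by Proposition 2.2.7 of \cite{KPX}.
\end{proof}

Let $R$ be the completed local ring of $X$ at $x_0$ and $\m$ its maximal ideal. It contains the elements $Y=\xi U_2U_1^{-1}-1$ and $s=s_1-s_2$, both of which lie in $\m$.

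\begin{Proposition}\label{relation}
There is an element $\mathbf{L}\in R$ with $\mathbf{L}\equiv\LI_\alpha(A)\bmod\m$ and $2Y=-\mathbf{L}s$.
\end{Proposition}

\begin{proof}
We have $\psi_2/\psi_3=\cyc\cdot\Delta$, where $\Delta(p)=(1+Y)^2$ and $\Delta(x)=\exp(s\log_px)$ on units. Put $\fa=(Y,s)$. For $n\geq1$ let $\overline{R}=R/(\m\fa+\m^n)$ and let $\overline{\fa}$ be the image of $\fa$. In $\overline{R}$ we have $\Delta=1+\eta$ with
$$\eta=2Y\ord_p+s\log_p\colon\Q_p^\ast\longrightarrow\overline{\fa}.$$
Over $\overline{R}$ the character $\cyc\cdot\Delta$ is a Galois character. So $(\bD_3/\bD_1)(\psi_3^{-1})$ defines a Galois cohomology class with values in the middle term of
$$0\longrightarrow\overline{\fa}(1)\longrightarrow\overline{R}(\cyc\cdot\Delta)\longrightarrow(\overline{R}/\overline{\fa})(1)\longrightarrow0.$$
By Lemma \ref{triangulation} its reduction modulo $\m$ is a non-zero multiple of $q_\alpha$. Its image in $\mathrm{H}^1(\Q_p,(\overline{R}/\overline{\fa})(1))$ is killed by the connecting homomorphism, which is the cup product with $\eta$. Since $\m\overline{\fa}=0$, we get $\eta\cup q_\alpha=0$. By local class field theory this means $\eta(q_\alpha)=0$.

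Thus $2Y+\LI_\alpha(A)s$ lies in $\m\fa+\m^n$ for all $n$, and hence in $\m\fa$. Write it as $2m_1Y+m_2s$ with $m_1,m_2\in\m$, and take $\mathbf{L}=(\LI_\alpha(A)-m_2)/(1-m_1)$.
\end{proof}

Let $E[\epsilon]$ be the ring of dual numbers. We make it an $\mathcal{A}$-algebra by $s_1\mapsto\epsilon$ and $s_2\mapsto-\epsilon$. Let $\bS_\epsilon$ be the generalized eigenspace for $x_0$ in the finite-dimensional space $\bS\otimes_{\mathcal{A}}E[\epsilon]$. It is an $R$-module, and $f\in\bS_\epsilon/\epsilon\bS_\epsilon$.

\begin{Corollary}\label{lift}
Every lift $\bff\in\bS_\epsilon$ of $f$ satisfies $U_2\bff=\xi(1-\LI_\alpha(A)\epsilon)U_1\bff$.
\end{Corollary}

\begin{proof}
By Proposition \ref{relation} we have $Y\bff=-\epsilon\mathbf{L}\bff$. Since $f$ is killed by $\m$, we have $\m\bff\subseteq\epsilon\bS_\epsilon$. Hence $\epsilon\mathbf{L}\bff=\LI_\alpha(A)\epsilon\bff$.
\end{proof}

\section{Leading terms}

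The Fourier coefficients of $\bff$ deform the harmonic cochains of $f$. We use them to evaluate a period of the distributions $\mu_t$, and then compute the derivative of $\Theta_\alpha$.

\subsection{Comparison of $\LI$-invariants}
Choose an even integer $r>0$ such that $\p^r\cap\OO$ is principal. Write a generator as $ae+b\eb$ and put $\varpi=a/b\in\Q_p^\ast$. Then $\ord_p(\varpi)=r$ and $\rec(\varpi)=1$. We define
$$\LI(K)=\log_p(\varpi)/\ord_p(\varpi)\in\Q_p.$$
The set $\FF=\Z_p-\varpi\Z_p$ is a fundamental domain for $\varpi^{\Z}$ in $\Q_p^\ast$. By \eqref{muequiv} we have $\mu_t(\varpi\Z_p)=\mu_t(\Z_p)$, so $\mu_t(\FF)=0$. For a continuous homomorphism $l\colon\Q_p^\ast\to E$ we put
$$I_t(l)=\int_{\FF}l\,d\mu_t+l(\varpi)\mu_t(\Z_p).$$
This is the integral against $\mu_t$ of the value at $\varpi$ of the cocycle attached to $l$ in \cite{DS} and in Section 1.2 of \cite{BG}.

\begin{Theorem}[Comparison]\label{comparison}
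For all $t\in\G_\infty$ we have $I_t(\log_p)=\LI_\alpha(A)\,I_t(\ord_p)$.
\end{Theorem}

\begin{proof}
We may assume that $f\neq0$. Put $l=\log_p-\LI_\alpha(A)\ord_p$ and consider the character $\delta=1+\epsilon l$ of $\Q_p^\ast$. We have to show that $I_t(l)=0$. Fix a lift $\bff$ as in Corollary \ref{lift}. For a basis $u$ of $K_p$, and with $Q$ and $d$ as in Section \ref{sec:cochains}, define
$$\Phi(u)=\xi^{o(u)}\det(t_pu)^{-2}\,(U_1^{-d}\bff)[Q;t_pu]\in E[\epsilon].$$
By (F2) this is independent of $Q$, and by (F4) it is congruent to $c(t;u)$ modulo $\epsilon$. It has the following properties.
\begin{enumerate}[(a)]
\item $\Phi(x_1u_1+yu_2,x_2u_2)=\delta(x_2/x_1)\Phi(u)$ for $x_1,x_2\in\Z_p^\ast$ and $y\in\Z_p$.
\item $\Phi(xu_1,xu_2)=\Phi(u)$ for $x\in\Q_p^\ast$, and $\Phi(\varpi\cdot u)=\Phi(u)$.
\item $U\Phi=\delta(p)\Phi$.
\item $\Phi(u)=O(p^{d/2})$ and $\Phi(u_1,u_2+yu_1)-\Phi(u)=O(|y|p^{d/2})$ for $y\in p\Z_p$.
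\end{enumerate}
Here (a) is (F1). Property (b) follows from (a) and the fact that multiplication by $p$ or by $ae+b\eb$ gives an isomorphism of indices. Property (c) follows from (F2) and Corollary \ref{lift}. For (d), note that $\alpha^{-1}U_1$ is unipotent on $\bS_\epsilon$. So the vectors $\alpha^dU_1^{-d}\bff$ lie in a fixed lattice, and we can apply (F3).

By (a) and (c) the formulae
$$\nu_+(x+y\Z_p)=\delta(y)^{-1}\Phi(xe+\eb,ye),\qquad \nu_-(x+y\Z_p)=\delta(y)^{-1}\Phi(e+x\eb,y\eb)$$
define two distributions on $\Q_p$. By (d) the first has order $1/2$ on $\FF$. Modulo $\epsilon$ we have $\nu_+\equiv\mu_t$. Since $(\eb,e)^\ast=(e,p\eb)$, Lemma \ref{cochains} (i) gives $\nu_-(p\Z_p)\equiv-\mu_t(\Z_p)$.

We compare the two distributions under inversion. Let $x\in\FF$ and $y=p^n$ with $n>r$. The basis $u=(xe+\eb,ye)$ admits $d=\ord_p(y/x)$, and
$$(u_1,u_2-yx^{-1}u_1)=\bigl(x(e+x^{-1}\eb),\ x(-yx^{-2}\eb)\bigr).$$
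Inversion maps $x+y\Z_p$ onto $x^{-1}+yx^{-2}\Z_p$. So (b) and (d) give
$$\nu_-\bigl((x+p^n\Z_p)^{-1}\bigr)=\delta(x)^2\,\nu_+(x+p^n\Z_p)+O(p^{-n/2}),$$
uniformly in $x$. We sum over the balls of radius $p^{-n}$ in $\FF$ and let $n\to\infty$. This yields
\begin{equation}\label{inversion}
\nu_-(\FF^{-1})=\int_\FF\delta^2\,d\nu_+=\nu_+(\FF)+2\epsilon\int_\FF l\,d\mu_t.
\end{equation}

Both masses can be computed from (b). The equality $\Phi(\eb,e)=\Phi(\eb,\varpi e)$ says that $\nu_+(\varpi\Z_p)=\delta(\varpi)^{-1}\nu_+(\Z_p)$. Hence
$$\nu_+(\FF)=\epsilon\,l(\varpi)\mu_t(\Z_p).$$
Likewise $\Phi(e,p\eb)=\Phi(e,p\varpi^{-1}\eb)$ says that $\nu_-(p\varpi^{-1}\Z_p)=\delta(\varpi)\nu_-(p\Z_p)$. As $\FF^{-1}=p\varpi^{-1}\Z_p-p\Z_p$, we get
$$\nu_-(\FF^{-1})=-\epsilon\,l(\varpi)\mu_t(\Z_p).$$
Substituting in \eqref{inversion} gives $2\epsilon I_t(l)=0$.
\end{proof}

\subsection{The exceptional zero formula}
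The map $\rec\colon\Z_p^\ast\to\G_\infty$ has finite kernel and cokernel. So there is a unique continuous homomorphism $\lambda\colon\G_\infty\to\Q_p$ with $\lambda\circ\rec=\log_p$ on $\Z_p^\ast$. Since $\rec(\varpi)=1$, we have
$$\lambda\circ\rec=\log_p-\LI(K)\ord_p$$
on $\Q_p^\ast$. For a character $\chi$ of $\G_0$ and $s$ close to $0$ we define the $p$-adic $L$-function
$$\Theta_\alpha(\chi,s)=\int\chi\exp(s\lambda)\,d\Theta_\alpha.$$

\begin{Theorem}[Leading term]\label{leading}
Let $\chi$ be a character of $\G_0$ with $\chi(\sigma)=\xi$. Then $\Theta_\alpha(\chi,0)=0$ and
$$\Theta_\alpha'(\chi,0)=\bigl(\LI_\alpha(A)-\LI(K)\bigr)\Bigl(1-\frac{\xi}{\alpha}\Bigr)^2\chi(\theta_0).$$
The zero at $s=0$ is simple if and only if $\chi(\theta_0)\neq0$.
\end{Theorem}

\begin{proof}
The vanishing is part of Proposition \ref{interpolation} (ii). Fix lifts $t\in\G_\infty$ of the elements of $\G_0$. We apply \eqref{unfold} with the lifts $t\sigma^j$. By \eqref{muequiv} and the assumption $\chi(\sigma)=\xi$ we obtain
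$$\Theta_\alpha'(\chi,0)=\int\chi\lambda\,d\Theta_\alpha=w_0^{-1}\sum_t\chi(t)\int_{p^j\Z_p^\ast}\bigl(\lambda(t)+\lambda(\rec(x))\bigr)\,d\mu_t(x)$$
for every $j$. Now sum over $0\leq j<r$. Since $\mu_t(\FF)=0$ and $\lambda(\rec(\varpi))=0$, this gives
$$r\,\Theta_\alpha'(\chi,0)=w_0^{-1}\sum_t\chi(t)I_t(\lambda\circ\rec)=\bigl(\LI_\alpha(A)-\LI(K)\bigr)\,w_0^{-1}\sum_t\chi(t)I_t(\ord_p).$$
The second equality is Theorem \ref{comparison}. Summation by parts and \eqref{muequiv} show that
$$I_t(\ord_p)=\sum_{j=1}^r\mu_t(p^j\Z_p)=\sum_{j=1}^r\xi^j\mu_{t\sigma^j}(\Z_p).$$
Therefore $w_0^{-1}\sum_t\chi(t)I_t(\ord_p)=r\chi(\Theta_\alpha^\flat)$, and the formula follows from Proposition \ref{interpolation} (ii). Finally, $\LI_\alpha(A)\neq\LI(K)$ by Theorem \ref{nonvanishing}, and $\alpha\neq\xi$.
\end{proof}

\begin{Corollary}[Non-vanishing of twists]
Let $\chi$ be any character of $\G_0$ with $\chi(\theta_0)\neq0$. Then $L(A/K,\chi\psi,1)\neq0$ for infinitely many finite order characters $\psi$ of the anticyclotomic $\Z_p$-extension of $K$.
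\end{Corollary}

\begin{proof}
A multiple of $\lambda$ maps $\G_\infty$ onto $\Z_p$. Let $\nu$ be the push-forward of $\chi\Theta_\alpha$ under this map. It has order $1/2$. It is non-zero by Proposition \ref{interpolation} (ii) if $\chi(\sigma)\neq\xi$, and by Theorem \ref{leading} if $\chi(\sigma)=\xi$.

Suppose that $\nu$ kills all characters of order greater than $p^k$. Then $\nu(a+p^n\Z_p)=p^{k-n}\nu(a+p^k\Z_p)$ for all $a$ and all $n\geq k$. The growth condition forces $\nu=0$, a contradiction. So by Proposition \ref{interpolation} (i) the representation $\pi$ has a non-zero Bessel period for infinitely many characters $\chi\psi$.

By Theorem 1.1 (1) of \cite{FM} and the remarks following it, a non-zero Bessel period implies that the partial $L$-function does not vanish at the centre, provided that $\pi$ is unramified and tempered at some finite place. This holds at every prime of good reduction. The omitted Euler factors of $L(A/K,\chi\psi,s)$ are finite and non-zero at $s=1$.
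\end{proof}

\begin{thebibliography}{BCGP21}

\bibitem[AIP]{AIP} F.~Andreatta, A.~Iovita and V.~Pilloni, $p$-adic families of Siegel modular cuspforms, \emph{Ann. of Math.} 181 (2015).

\bibitem[BDGP]{BDGP} K.~Barr\'e-Sirieix, G.~Diaz, F.~Gramain and G.~Philibert, Une preuve de la conjecture de Mahler--Manin, \emph{Invent. Math.} 124 (1996).

\bibitem[BC]{BC} J.~Bella\"iche and G.~Chenevier, Families of Galois representations and Selmer groups, \emph{Ast\'erisque} 324 (2009).

\bibitem[Ben]{Ben} D.~Benois, A generalization of Greenberg's $\LI$-invariant, \emph{Amer. J. Math.} 133 (2011).

\bibitem[Ber]{Ber} L.~Berger, \'Equations diff\'erentielles $p$-adiques et $(\varphi,N)$-modules filtr\'es, \emph{Ast\'erisque} 319 (2008).

\bibitem[BG]{BG} F.~Bergunde and L.~Gehrmann, Leading terms of anticyclotomic Stickelberger elements and $p$-adic periods, \emph{Trans. Amer. Math. Soc.} 370 (2018).

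\bibitem[BD]{BD} M.~Bertolini and H.~Darmon, $p$-adic periods, $p$-adic $L$-functions, and the $p$-adic uniformization of Shimura curves, \emph{Duke Math. J.} 98 (1999).

\bibitem[BDI]{BDI} M.~Bertolini, H.~Darmon and A.~Iovita, Families of automorphic forms on definite quaternion algebras and Teitelbaum's conjecture, \emph{Ast\'erisque} 331 (2010).

\bibitem[BCGP21]{BCGP1} G.~Boxer, F.~Calegari, T.~Gee and V.~Pilloni, Abelian surfaces over totally real fields are potentially modular, \emph{Publ. Math. IH\'ES} 134 (2021).

\bibitem[BCGP25]{BCGP2} G.~Boxer, F.~Calegari, T.~Gee and V.~Pilloni, Modularity theorems for abelian surfaces, arXiv:2502.20645.

\bibitem[BK]{BK} A.~Brumer and K.~Kramer, Paramodular abelian varieties of odd conductor, \emph{Trans. Amer. Math. Soc.} 366 (2014).

\bibitem[BPP+]{BPP} A.~Brumer, A.~Pacetti, C.~Poor, G.~Tornar\'ia, J.~Voight and D.~Yuen, On the paramodularity of typical abelian surfaces, \emph{Algebra Number Theory} 13 (2019).

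\bibitem[Ch]{Ch} G.~Chenevier, Familles $p$-adiques de formes automorphes pour $\GL_n$, \emph{J. Reine Angew. Math.} 570 (2004).

\bibitem[CI]{CI} R.~Coleman and A.~Iovita, The Frobenius and monodromy operators for curves and abelian varieties, \emph{Duke Math. J.} 97 (1999).

\bibitem[Co]{Co} P.~Colmez, Invariants $\LI$ et d\'eriv\'ees de valeurs propres de Frobenius, \emph{Ast\'erisque} 331 (2010).

\bibitem[DS]{DS} S.~Dasgupta and M.~Spie\ss, Partial zeta values, Gross's tower of fields conjecture, and Gross--Stark units, \emph{J. Eur. Math. Soc.} 20 (2018).

\bibitem[FM]{FM} M.~Furusawa and K.~Morimoto, On the Gross--Prasad conjecture with its refinement for $(\mathrm{SO}(5),\mathrm{SO}(2))$ and the generalized B\"ocherer conjecture, \emph{Compos. Math.} 160 (2024).

\bibitem[GR]{GR} L.~Gehrmann and G.~Rosso, Big principal series, $p$-adic families and $\LI$-invariants, \emph{Compos. Math.} 158 (2022).

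\bibitem[Gr]{Gr} R.~Greenberg, Trivial zeros of $p$-adic $L$-functions, \emph{Contemp. Math.} 165 (1994).

\bibitem[GS]{GS} R.~Greenberg and G.~Stevens, $p$-adic $L$-functions and $p$-adic periods of modular forms, \emph{Invent. Math.} 111 (1993).

\bibitem[HY]{HY} M.-L.~Hsieh and S.~Yamana, Bessel periods and anticyclotomic $p$-adic spinor $L$-functions, arXiv:1810.03231.

\bibitem[KPX]{KPX} K.~Kedlaya, J.~Pottharst and L.~Xiao, Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules, \emph{J. Amer. Math. Soc.} 27 (2014).

\bibitem[Liu]{Liu} Z.~Liu, Nearly overconvergent Siegel modular forms, \emph{Ann. Inst. Fourier} 69 (2019).

\bibitem[Mar]{Mar} J.~Marzec, Non-vanishing of fundamental Fourier coefficients of paramodular forms, \emph{J. Number Theory} 182 (2018); numbering as in arXiv:1607.03007.

\bibitem[MTT]{MTT} B.~Mazur, J.~Tate and J.~Teitelbaum, On $p$-adic analogues of the conjectures of Birch and Swinnerton-Dyer, \emph{Invent. Math.} 84 (1986).

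\bibitem[Mok]{Mok} C.~P.~Mok, Galois representations attached to automorphic forms on $\GL_2$ over CM fields, \emph{Compos. Math.} 150 (2014).

\bibitem[Mol]{Mol} S.~Molina, Anticyclotomic $p$-adic $L$-functions and the exceptional zero phenomenon, \emph{Trans. Amer. Math. Soc.} 372 (2019).

\bibitem[PR]{PR} B.~Perrin-Riou, Fonctions $L$ $p$-adiques d'une courbe elliptique et points rationnels, \emph{Ann. Inst. Fourier} 43 (1993).

\bibitem[RS]{RS} B.~Roberts and R.~Schmidt, \emph{Local newforms for $\mathrm{GSp}(4)$}, Lecture Notes in Math. 1918, Springer, 2007.

\bibitem[Sp]{Sp} M.~Spie\ss, On special zeros of $p$-adic $L$-functions of Hilbert modular forms, \emph{Invent. Math.} 196 (2014).

\bibitem[We]{We} R.~Weissauer, Four dimensional Galois representations, \emph{Ast\'erisque} 302 (2005).

\bibitem[Xie]{Xie} B.~Xie, Anticyclotomic exceptional zero phenomenon for Hilbert modular forms, arXiv:2101.00766.

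\end{thebibliography}
\end{document}
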